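\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Ad}{{\mathbb A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\St}{{\rm St}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sr}{\operatorname{sr}}
\newcommand{\inv}{^{-1}}
\newcommand{\up}{{}^*\!}

\title[Bounded generation of unit groups]{Bounded generation of the unit groups of orders and of integral group rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
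\subjclass[2020]{20H05, 16U60; 19B37, 20C05}
\keywords{Bounded generation; Division algebras; Integral group rings}

\begin{document}

\begin{abstract}
A group is boundedly generated if it is a product of finitely many cyclic subgroups. Let $\Lambda$ be an order in a finite dimensional rational division algebra. We prove that $\SL_n(\Lambda)$ is boundedly generated if $n\ge 3$, and also if $n=2$ and $\Lambda$ has infinitely many units. This settles the bounded generation problem for the isotropic arithmetic groups of inner type $A$. We deduce that the unit group of an order in a semisimple rational algebra is boundedly generated exactly when the algebra has no exceptional simple component. In particular, we determine the finite groups $G$ for which the unit group of $\Z G$ is boundedly generated.
\end{abstract}

\maketitle

\section{Introduction}

A group $\Gamma$ is \emph{boundedly generated} if $\Gamma=\langle \gamma_1\rangle\cdots\langle\gamma_r\rangle$ for some $\gamma_1,\dots,\gamma_r\in\Gamma$. This property is inherited by quotients and by finite direct products, and it depends only on the commensurability class of $\Gamma$.

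Let $A$ be a semisimple $\Q$-algebra of finite dimension. The unit groups $\U(\Delta)$ of the $\Z$-orders $\Delta$ of $A$ are commensurable with each other, and we ask for which $A$ they are boundedly generated. If $A=\prod_i M_{n_i}(D_i)$ and $\Lambda_i$ is a maximal order in the division algebra $D_i$, then $\U(\Delta)$ is commensurable with $\prod_i\GL_{n_i}(\Lambda_i)$. So the question concerns the groups $\SL_n(\Lambda)$ of matrices of reduced norm one over an order $\Lambda$ in a division algebra.

For commutative $\Lambda$ the answer is known. Carter and Keller \cite{CK} proved that $\SL_n(\Lambda)$ is boundedly generated for $n\ge 3$. Carter, Keller and Paige proved the same for $n=2$ if $\Lambda$ has infinitely many units (see \cite{Morris}, and \cite{MRS} for an explicit bound). It is a long-standing problem to extend this to all isotropic arithmetic groups of higher rank. Tavgen' \cite{Tavgen} treated the split groups and most quasi-split groups, and Erovenko and Rapinchuk \cite{ER} treated the orthogonal groups of Witt index at least two. Some unitary groups and some groups over quaternion algebras are considered in the thesis of Heald \cite{Heald}. In the opposite direction, Corvaja, Rapinchuk, Ren and Zannier \cite{CRRZ} showed that infinite arithmetic subgroups of anisotropic simple groups are never boundedly generated. For $\SL_n$ over an arbitrary division algebra, with $n\ge2$, the congruence subgroup problem in higher rank was solved by Bak and Rehmann \cite{BR}, but to our knowledge bounded generation has remained open.

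As is usual in the theory of group rings (see \cite{CdR}), a simple algebra is called \emph{exceptional} when it is
\begin{itemize}
\item[(EC1)] a division algebra which is neither a field nor a totally definite quaternion algebra, or
\item[(EC2)] $M_2(D)$, where $D$ is $\Q$, an imaginary quadratic field or a definite quaternion algebra over $\Q$.
\end{itemize}
The algebras $D$ in (EC2) are precisely the division algebras whose orders have finite unit groups.

Our main results are the following. Here $E_n(\Lambda)$ is the group generated by the elementary matrices.

\begin{theorem}\label{MainSL}
Let $\Lambda$ be a maximal order in a finite dimensional rational division algebra. Assume that $n\ge 3$, or that $n=2$ and $\U(\Lambda)$ is infinite. Then $E_n(\Lambda)$ has finite index in $\SL_n(\Lambda)$, and there is an integer $r$ such that every element of $E_n(\Lambda)$ is a product of at most $r$ elementary matrices. In particular, $\SL_n(\Lambda)$ is boundedly generated.
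\end{theorem}

\begin{theorem}\label{Main}
Let $\Delta$ be an order in a finite dimensional semisimple rational algebra $A$. Then $\U(\Delta)$ is boundedly generated if and only if no simple component of $A$ is exceptional.
\end{theorem}

The finiteness of the index in Theorem~\ref{MainSL} is known, and the new assertion is the existence of $r$. Our proof gives no explicit value for it.

Caicedo and del R\'{\i}o \cite[Theorem~1.1]{CdR} listed the finite groups whose rational group algebra has an exceptional component while those of their proper quotients have none. They call these groups \emph{CSP'-critical}. The list consists of three infinite families and finitely many further groups. Theorem~\ref{Main} therefore gives a description by forbidden quotients.

\begin{corollary}\label{GroupRings}
For a finite group $G$ the following are equivalent.
\begin{enumerate}
\item $\U(\Z G)$ is boundedly generated.
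\item $\Q G$ has no exceptional component.
\item No quotient of $G$ is CSP'-critical.
\end{enumerate}
\end{corollary}

The proof of Theorem~\ref{MainSL} runs as follows. As in the work of Carter, Keller and Paige, we replace $\Lambda$ by an ultrapower $R$, so that the task is to prove that $E_n(R)$ has finite index in the ultrapower of $\SL_n(\Lambda)$. A uniform version of Wang's theorem \cite{Wang} takes care of the primes where the division algebra ramifies and provides a subgroup $\Gamma$ of finite index (Proposition~\ref{Wang}). We then prove that $\Gamma/E_n(R)$ is an abelian group, and that the class of an element close to $1$ is unchanged by rational conjugation (Proposition~\ref{Central}). This yields a central extension of an adelic group, modelled on the one in the congruence subgroup problem \cite{BMS,Serre}. The adelic group is a special linear group over a \emph{commutative} ring. Hence the extension is controlled by the $K_2$ of that ring, and the commutative theorem shows that $\Gamma/E_n(R)$ is finite (Proposition~\ref{Finite}).

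\section{Notation and tools}\label{SectionNotation}

For a ring $R$ we write $R^\times=\U(R)$. The elementary matrix with entry $a$ in position $(i,j)$, $i\ne j$, is $e_{ij}(a)$. The Steinberg group $\St_m(R)$ has generators $x_{ij}(a)$, and the elements $h_{ij}(u)$ and the symbols $\{u,v\}$ are as in \cite{Milnor}. Recall that $E_2(R)$ is normalized by the diagonal matrices and contains $\diag(u,u\inv)$ and $\diag(uvu\inv v\inv,1)$ for all $u,v\in R^\times$.

The stable rank of $R$ is denoted $\sr(R)$. Thus $\sr(R)=1$ means that $a+bR$ contains a unit whenever $aR+bR=R$. Semilocal rings, products of local rings and rings of adeles have stable rank $1$. Orders and their central localizations have stable rank at most $2$.

We need the commutative case in its uniform version.

\begin{theorem}[Carter--Keller--Paige {\cite[Theorem~1.2]{Morris}}]\label{CKP}
Given $n\ge2$ and $k$ there is an integer $r$ with the following property. Let $B$ be an order in a number field of degree at most $k$, with $B^\times$ infinite if $n=2$. Then $[\SL_n(B):E_n(B)]\le r$, and every element of $E_n(B)$ is a product of at most $r$ elementary matrices.
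\end{theorem}

The next facts require no finiteness conditions on the rings.

\begin{theorem}\label{KTheory}
Let $R$ be a ring.
\begin{enumerate}
\item\label{Stab} \cite{Bass,Vas69} If $\sr(R)\le s<n$, then $\GL_n(R)=E_n(R)\GL_s(R)$ and $E_n(R)$ is the kernel of $\GL_n(R)\to K_1(R)$.
\item\label{Swap} \cite{Vas69} If $X,Y\in M_n(R)$ and $1+XY$ is invertible, then so is $1+YX$, and the two have the same class in $K_1(R)$.
\item\label{Steinberg} \cite{Milnor,vdKS,vdK} Suppose that $R$ is commutative, $\sr(R)=1$, $2\in R^\times$ and $m\ge4$. Then $\St_m(R)$ is perfect, all its central extensions split, and the kernel of $\St_m(R)\to \SL_m(R)$ maps isomorphically onto $K_2(R)$.
\item\label{Symbols} \cite{Stein} If $R$ is commutative and semilocal, and at most one of its maximal ideals has index $2$, then $K_2(R)$ is generated by the symbols $\{u,v\}$ with $u,v\in R^\times$.
\item\label{MV} \textup{(Karoubi; see \cite[V.7.5]{Weibel})} Let $R\to\widehat R$ be a homomorphism of commutative rings. Let $S\subseteq R$ be a multiplicative set whose elements $s$ are non-zero-divisors in both rings and induce isomorphisms $R/sR\to\widehat R/s\widehat R$. Then there is an exact sequence
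$$K_2(S\inv R)\oplus K_2(\widehat R)\to K_2(S\inv\widehat R)\to K_1(R)\to K_1(S\inv R)\oplus K_1(\widehat R).$$
\end{enumerate}
\end{theorem}

Besides the Hasse norm theorem and the existence of primes in ray classes, we use the following arithmetic results (see \cite{Reiner}, \cite[Chapter~7]{PR} and \cite[Chapter~X]{AT}).

\begin{theorem}\label{Arithmetic}
Let $D$ be a central division algebra of degree $d\ge2$ over a number field $K$ with ring of integers $\OO$, and let $\Lambda$ be a maximal order in $D$.
\begin{enumerate}
\item\label{Norms} Every totally positive element of $K$ is a reduced norm from $D$. For each prime $\p$ the map $\Nrd:\Lambda_\p^\times\to\OO_\p^\times$ is open and surjective.
\item \textup{(Weak approximation)} $\SL_1(D)$ is dense in every finite product of the groups $\SL_1(D_v)$.
\item \textup{(Strong approximation)} Let $\Sigma$ be a finite set of places containing the infinite ones and a place $v$ with $\SL_1(D_v)$ non-compact. Then $\SL_1(D)$ is dense in the restricted product of the groups $\SL_1(D_\p)$, $\p\notin\Sigma$.
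\item\label{GW} \textup{(Grunwald--Wang)} $D$ has a maximal subfield $C$, cyclic over $K$, such that every real place of $K$ at which $D$ splits is completely split in $C$.
\end{enumerate}
\end{theorem}

Fix a non-principal ultrafilter on the set $\N$ of positive integers, and write $\up X$ for the ultrapower of $X$. By \L o\'s's theorem, first order statements pass from $X$ to $\up X$. This applies to upper bounds on the stable rank, and to statements about products of a bounded number of elementary matrices. Note that $E_n(\up\Lambda)$ consists of the \emph{finite} products of elementary matrices, so it may be smaller than $\up(E_n(\Lambda))$. The following compactness argument is the one used in \cite{Morris}.

\begin{lemma}\label{Compact}
If $E_n(\up\Lambda)$ has finite index in $\up(\SL_n(\Lambda))$, then the conclusion of Theorem~\ref{MainSL} holds.
\end{lemma}

\begin{proof}
The larger group $\up(E_n(\Lambda))$ also has finite index, so $[\SL_n(\Lambda):E_n(\Lambda)]$ is finite. Let $X_r$ be the set of products of at most $r$ elementary matrices over $\Lambda$. Then $\up(E_n(\Lambda))$ is the union of the sets $g_i\up X_r$, for $r\in\N$ and finitely many $g_i$. Ultrapowers are countably saturated, so a single $r$ suffices. Thus finitely many translates of $X_r$ cover $E_n(\Lambda)$, and $E_n(\Lambda)=X_{r'}$ for some $r'$. Finally, each $e_{ij}(\Lambda)$ is a finitely generated abelian group.
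\end{proof}

\section{Sufficiency}

In this section we prove Theorem~\ref{MainSL} and deduce the ``if'' part of Theorem~\ref{Main}. Let $\Lambda$ and $n$ be as in Theorem~\ref{MainSL}. By Theorem~\ref{CKP} we may assume that $\Lambda$ is not commutative. Let $D,K,\OO,d$ and $C$ be as in Theorem~\ref{Arithmetic}, and put $m=nd\ge4$.

Fix an even $N\in\N$ divisible by every prime of $K$ which ramifies in $D$ or in $C$. Let $S$ be the set of positive integers prime to $N$. For an abelian group or ring $X$ put
$$X'=S\inv X,\qquad X_N=X\otimes\prod_{p\mid N}\Z_p,\qquad \widehat X=X\otimes\prod_{p\nmid N}\Z_p .$$
The ring $\Lambda'$ is semilocal, with $N$ in its radical. We identify $\widehat\Lambda$ with $M_d(\widehat\OO)$, so that the reduced norm becomes the determinant. Let $\Ad=S\inv\widehat\OO$ be the ring of finite adeles away from $N$. Finally put
$$R=\up\Lambda,\quad R'=\up(\Lambda'),\quad E=E_n(R),\quad \G=E_n(R'),\quad \Gamma=\G\cap\GL_n(R).$$
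Then $E\subseteq\Gamma\subseteq\up(\SL_n(\Lambda))$, and $\G$ is the kernel of $\GL_n(R')\to K_1(R')$ by Theorem~\ref{KTheory}(\ref{Stab}). For $q\in\up\N$, let $\Gamma(q)$ be the group of elements of $\Gamma$ congruent to $1$ modulo $q$, and let $E(q)$ be the group generated by the $e_{ij}(qR)$.

\begin{lemma}\label{Dense}
$\Gamma=E\,\Gamma(q)$ for every $q\in\up\N$.
\end{lemma}

\begin{proof}
Write $q=q_0s$, where $s\in\up S$ and $q_0$ is divisible only by primes dividing $N$. Let $\gamma\in\Gamma$. As $R'/q_0R'=R/q_0R$, the image of $\gamma$ modulo $q_0$ lies in $E_n(R/q_0R)$. As $\gamma\in\SL_m(\up\widehat\OO)=E_m(\up\widehat\OO)=E_n(M_d(\up\widehat\OO))$, its image modulo $s$ lies in $E_n(R/sR)$. So its image modulo $q$ lies in $E_n(R/qR)$, and this group is the image of $E$.
\end{proof}

When strong approximation is available, non-commutativity gives a very short division algorithm.

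\begin{lemma}\label{Euclid}
Let $\Lambda_1=\Lambda[1/\ell]$, where either $\ell$ is a prime not dividing $N$, or $\ell=1$ and $\SL_1(\Lambda)$ is infinite. Let $s\in S$ and let $\gamma\in\GL_2(\Lambda_1)$ be congruent to $1$ modulo $s$. Then
$$\gamma\in \diag(w,w')\,e_{21}(\Lambda_1)\,e_{12}(s\Lambda_1)\,e_{21}(\Lambda_1)\,e_{12}(s\Lambda_1)$$
for some $w,w'\in\Lambda_1^\times$.
\end{lemma}

\begin{proof}
Let $(a,sb)$ be the first row of $\gamma$, so that $a\Lambda_1+b\Lambda_1=\Lambda_1$. We first find $\pi\in b+a\Lambda_1$ which is invertible modulo $sN$ and does not lie in $\p\Lambda_1$ for any prime $\p$ of $\OO[1/\ell]$. If $a=0$ take $\pi=b$. Otherwise choose a positive multiple $M$ of $sN$ in $a\Lambda_1$, and then $b_1\in b+a\Lambda_1$ invertible modulo $M$. The $\OO[1/\ell]$-module $\Lambda_1$ is projective of rank $d^2\ge4$, so it has a free summand of rank two, with coordinates $\xi$ and $\eta$. Adding elements of $M\Lambda_1$ to $b_1$, first make $\xi$ non-zero, and then make $\eta$ prime to the primes which divide $\xi$ but not $M$. The resulting element is $\pi$.

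Next we find $w\in\SL_1(\Lambda_1)$ with $w\in a+s\pi\Lambda_1$. By strong approximation it is enough to do so locally, at each prime $\p$ dividing $s\Nrd(\pi)$. If $\p\mid s$ then $\pi$ is a unit at $\p$, and we take $w=1$. Otherwise $\p\nmid N$ and $\Lambda_\p=M_d(\OO_\p)$. Choose a unit $a_1\in a+\pi\Lambda_\p$. As $\pi\notin\p\Lambda_\p$, the image of $\pi$ contains a basis vector of $\OO_\p^d$. Rescaling this vector, we obtain $g\in 1+\pi\Lambda_\p$ with $\det g=\det a_1\inv$. Then $w=ga_1$ is a local solution.

Right multiplication by elements of $e_{12}(s\Lambda_1)$, $e_{21}(\Lambda_1)$ and $e_{12}(s\Lambda_1)$ now changes the first row successively to $(a,s\pi)$, $(w,s\pi)$ and $(w,0)$. The lemma follows.
\end{proof}

The next proof is a form of the norm argument behind Wang's theorem \cite{Wang}, with control of the denominators at $N$.

\begin{proposition}\label{Wang}
$\Gamma$ has finite index in $\up(\SL_n(\Lambda))$.
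\end{proposition}

\begin{proof}
We have to show that $\up(\SL_n(\Lambda))$ has finite image in $K_1(R')$. Choose a prime $\ell\nmid N$ which splits completely in $C$, and put $W=\SL_1(\Lambda[1/\ell])$. By Theorem~\ref{KTheory}(\ref{Stab}) and Lemma~\ref{Euclid} with $s=1$, it suffices to show that $\up W$ has finite image in $K_1(R')$.

Put $\mathfrak c=C\cap\Lambda'$. For a maximal subfield $L$ of $D$ put $\mathfrak l=L\cap\Lambda'$ and
$$B=L\otimes_KC,\qquad \mathfrak b=\mathfrak l\otimes\mathfrak c,\qquad M_1=\Lambda'\otimes\mathfrak c,\qquad M_2=\Lambda'\otimes\mathfrak l,$$
the last three products being taken over the principal ideal domain $\OO'$. Both $M_i$ are free left $\Lambda'$-modules of rank $d$. The element $l\otimes c$ of $\mathfrak b$ acts on them by
$$x\otimes c_1\mapsto xl\otimes c_1c\qquad\text{and}\qquad x\otimes l_1\mapsto xc\otimes l_1l.$$
The $(D\otimes_KB)$-modules $\Q M_1$ and $\Q M_2$ are both free of rank $d$ over $B$, which is a product of fields. So they are isomorphic. Hence for some $k\ge1$ there is an isomorphism $f$ between them with
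\begin{equation}\label{Isogeny}
N^kM_2\subseteq f(M_1)\subseteq M_2 .
\end{equation}

Let $\sigma$ generate $\Gal(C/K)$, and let $y\in\Lambda$ induce $\sigma$ by conjugation. Fix $k$ so that (\ref{Isogeny}) can be achieved for $L=C$, so that $N^ky\inv\in\Lambda'$, and so that $N^k\varepsilon\in\mathfrak c\otimes\mathfrak c$ for a primitive idempotent $\varepsilon$ of $C\otimes_KC\cong C^d$. For $c\in C$ put
$$\theta(c)=\frac1d\sum_{i=0}^{d-1}c\,\sigma(c)\cdots\sigma^{i-1}(c).$$
As $\theta$ is continuous and $\theta(1)=1$, we can fix $j\ge k$ with $\theta(1+N^j\mathfrak c)\subseteq 1+N^k\mathfrak c$.

Let $V$ be the set of elements $gw_0g\inv$, where $g\in\Lambda_N^\times$, and $w_0\in 1+N^{j+k}\mathfrak c_N$ has norm $1$ and generates the $K_N$-algebra $C_N$. It is a non-empty open subset of $\SL_1(\Lambda_N)$, because conjugation is a submersion at regular semisimple elements. By strong approximation, $W\cap V$ contains a coset of a subgroup of finite index in $W$. So it is enough to prove that $\up(W\cap V)$ has trivial image in $K_1(R')$.

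Let $w=gw_0g\inv\in W\cap V$ and take $L=K(w)$. Then $L_N=gC_Ng\inv$. The maps $x\otimes c\mapsto xg\otimes c$ and $x\otimes l\mapsto x\otimes g\inv lg$ identify $(M_1)_N$ and $(M_2)_N$ with the corresponding modules for $L=C$. Thus (\ref{Isogeny}) has a solution after completion, with our fixed $k$. The condition is open, and ${\rm Hom}_{D\otimes B}(\Q M_1,\Q M_2)$ is dense in its completion. So (\ref{Isogeny}) has a global solution $f$.

The algebra $B$ is Galois over $L$ with cyclic group $\langle\sigma\rangle$, and we claim that $w$ is a local norm from $B$ everywhere. At the places over $N$, under the identification above, $w$ is the norm of $1+((w_0-1)\otimes1)\varepsilon\in1+N^j\mathfrak b_N$. The places over $\ell$ split in $B$. At the other finite places $B$ is unramified and $w$ is a unit. A real place of $L$ lies over a place where $D$ splits, so it splits in $B$. This proves the claim, and $w$ is a global norm by the Hasse norm theorem. By Hilbert's Theorem~90, the elements of norm one in $B$ are dense among those in $B_N$. Hence there is $z\in 1+N^j\mathfrak b$ with ${\rm N}_{B/L}(z)=w$.

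Use $\OO'$-bases of $\mathfrak c$ and $\mathfrak l$ as bases of $M_1$ and $M_2$. Then $z$ acts by matrices $Z_1\in\GL_d(\mathfrak l)$ and $Z_2\in\GL_d(\mathfrak c)$, both congruent to $1$ modulo $N^j$, with
$$\det Z_1=w,\qquad \det Z_2=c:={\rm N}_{B/C}(z),\qquad Z_1f=fZ_2 .$$
By (\ref{Isogeny}) the matrices $f$ and $Y=f\inv(Z_1-1)$ have entries in $\Lambda'$, and $Z_1=1+fY$, $Z_2=1+Yf$. Moreover ${\rm N}_{C/K}(c)={\rm N}_{L/K}(w)=1$. So $c=x\sigma(x)\inv$, where $x=\theta(c)\in1+N^k\mathfrak c$. With $y_1=(x-1)y\inv\in\Lambda'$ we have $x=1+y_1y$ and $\sigma(x)=1+yy_1$.

Now let $w\in\up(W\cap V)$, and take the ultraproducts of these data. The ultraproducts of the rings $\mathfrak l$ and $\mathfrak c$ are commutative subrings of $R'$ of stable rank one. Hence parts (\ref{Stab}) and (\ref{Swap}) of Theorem~\ref{KTheory} give
$$[w]=[Z_1]=[Z_2]=[c]=[x]-[\sigma(x)]=0\quad\text{in }K_1(R').\qedhere$$
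\end{proof}

Two more lemmas are needed when $n=2$ and the centre has infinitely many units. The first is a bounded version of a lemma of Vaserstein \cite{Vas72}.

\begin{lemma}\label{Conjugation}
Suppose that $n=2$ and $\OO^\times$ is infinite. For every $g\in\GL_2(\up D)$ there is $q\in\up\N$ with $gE(q)g\inv\subseteq E$.
\end{lemma}

\begin{proof}
For $c,y\in D$ put $t_c(y)=e_{12}(c)e_{21}(y)e_{12}(-c)$. Conjugation by an element of $\GL_2(D)$ maps each of $e_{12}(D)$ and $e_{21}(D)$ onto $e_{12}(D)$ or onto some $t_c(D)$, and it is $\Q$-linear in the parameter. So it suffices to find $r_1$ with the following property: for every $c\in D$ there is $q\in\N$ such that each element of $t_c(q\Lambda)$ is a product of at most $r_1$ elementary matrices over $\Lambda$.

Let $\lambda_1,\dots,\lambda_k$ be a $\Z$-basis of $\Lambda$, let $\lambda_0=0$, and take $r$ from Theorem~\ref{CKP}. Put $L_i=K(c-\lambda_i)$ and $B_i=L_i\cap\Lambda$. The order $B_i$ contains $\OO$, so it has infinitely many units. There is a full lattice $I_i$ in $L_i$ with $t_{c-\lambda_i}(I_i)\subseteq\SL_2(B_i)$. For $y\in r!\,I_i$ the matrix $t_{c-\lambda_i}(y)$ is an $r!$-th power in $\SL_2(B_i)$, so it lies in $E_2(B_i)$. Therefore
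$$t_c(y)=e_{12}(\lambda_i)\,t_{c-\lambda_i}(y)\,e_{12}(-\lambda_i)$$
is a product of at most $r+2$ elementary matrices. Since $\lambda_i\in L_0+L_i$, the fields $L_i$ span $D$. Thus $\sum_i r!\,I_i$ contains some $q\Lambda$, and $r_1=(k+1)(r+2)$ will do.
\end{proof}

The second adapts an argument of Serre \cite{Serre}.

\begin{lemma}\label{Units}
Suppose that $n=2$ and $\OO^\times$ is infinite. There is $v\in\OO^\times$, $v\ne 1$, such that $t=\diag(v,1)$ satisfies
$$t^{\pm1}\gamma t^{\mp1}\in E(q)\,\gamma\,E(q)$$
for all $q\in\up\N$ and all $\gamma\in\GL_2(R)$ congruent to $1$ modulo $q$.
\end{lemma}

\begin{proof}
Let $u\in\OO^\times$ have infinite order. Choose $e_0$ so that the maximal abelian subfield of $K$ lies in $\Q(\zeta_{e_0})$, and put $e=12e_0$ and $v=u^e$. We treat $q\in\N$ and $\gamma\in\GL_2(\Lambda)$, using an absolutely bounded number of elementary matrices. The lemma then follows by passing to the ultrapower.

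Let $\gamma=\left(\begin{smallmatrix}a&b\\c&*\end{smallmatrix}\right)$, and write $t_\epsilon=\diag(\epsilon,1)$ for $\epsilon\in\OO^\times$. If $a\ne0$ then
\begin{equation}\label{Torus}
t_\epsilon\gamma t_\epsilon\inv=e_{21}\big((\epsilon\inv-1)ca\inv\big)\,\gamma\,e_{12}\big((\epsilon-1)a\inv b\big).
\end{equation}
If $\epsilon\equiv1$ modulo $\Nrd(a)$, both parameters on the right lie in $q\Lambda$. This settles the case $b=0$, where $a$ is a unit. Assume that $b\neq0$.

We claim that there are non-zero $a_1,a_2\in a+bq\Lambda$ such that the orders $n_i$ of $u$ modulo $\Nrd(a_i)$ satisfy $\gcd(n_1,n_2)\mid e$. Granting this, write $v^{\pm1}=\epsilon_1\epsilon_2$ with $\epsilon_i$ a power of $u^{n_i}$. Some $\gamma_i\in\gamma e_{21}(q\Lambda)$ has upper left entry $a_i$. Apply (\ref{Torus}) to $\gamma_1,\epsilon_1$ and to $\gamma_2,\epsilon_2$. Since $t_\epsilon$ normalizes each $e_{ij}(q\Lambda)$, this gives the result.

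To prove the claim, choose a positive multiple $M$ of $N$ in $bq\Lambda$. As $a\Lambda+bq\Lambda=\Lambda$, there is $a_1\in a+bq\Lambda$ invertible modulo $M$. This determines $n_1$. Let $M_1$ be a power of $M$ with $1+M_1\OO_\p\subseteq\Nrd(1+M\Lambda_\p)$ for all $\p\mid M$. Let $\mathcal C$ be the narrow ray class group of $K$ modulo $M_1en_1$, and let $\kappa\in\mathcal C$ lift the narrow ray class of $\Nrd(a_1)\OO$ modulo $M_1$. The absolute norm defines $\chi:\mathcal C\to(\Z/en_1\Z)^\times$. Its image is $\Gal(K(\zeta_{en_1})/K)$, which contains all classes congruent to $1$ modulo $e_0$.

For a prime $l\mid n_1$, let $l^*$ be the least power of $l$ not dividing $e$. At least four units modulo $l^*$ are congruent to $1$ modulo the $l$-part of $e_0$. So there is $\kappa_1\in\mathcal C$ such that, for every $l\mid n_1$, the value $\chi(\kappa_1)$ differs from both $1$ and $\chi(\kappa)$ modulo $l^*$. Choose primes $\p_1\in\kappa_1$ and $\p_2\in\kappa\kappa_1\inv$. They do not divide $Mn_1$, and their norms are not $1$ modulo any $l^*$. Moreover $\p_1\p_2=\nu\OO$, where $\nu/\Nrd(a_1)$ is totally positive and congruent to $1$ modulo $M_1$.

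By Theorem~\ref{Arithmetic}(\ref{Norms}), $\nu$ is a reduced norm from $D$. For every prime $\p$ it is also the reduced norm of an element of $a_1+M\Lambda_\p$. Strong approximation away from $\p_1$ now gives $x\in D$ with $\Nrd(x)=\nu$ and $x\in a_1+M\Lambda_\p$ for all $\p\ne\p_1$. Let $\varpi\equiv1\bmod M$ generate a large power of $\p_1$. Then $a_2=\varpi x$ lies in $a_1+M\Lambda$, and only $\p_1$ and $\p_2$ divide $\Nrd(a_2)$. Hence no $l^*$ divides $n_2$, which proves the claim.
\end{proof}

\begin{proposition}\label{Central}
$E$ is normal in $\Gamma$ and $H=\Gamma/E$ is abelian. If $\delta:\Gamma\to H$ is the quotient map, then for every $x\in\G$ there is $s\in\up S$ such that
\begin{equation}\label{Admissible}
x\gamma x\inv\in\Gamma\quad\text{and}\quad\delta(x\gamma x\inv)=\delta(\gamma)\qquad\text{for all }\gamma\in\Gamma(s).
\end{equation}
\end{proposition}

\begin{proof}
Once the first assertion is known, call $x\in\GL_n(R')$ \emph{admissible} if (\ref{Admissible}) holds for some $s\in\up S$. If $s_0x$ and $s_0x\inv$ have entries in $R$, then $x^{\pm1}\Gamma(s_0^2s)x^{\mp1}\subseteq\Gamma(s)$. It follows that the admissible elements form a group containing $E$. We distinguish three cases.

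(1) \emph{$n\ge3$.} By Theorem~\ref{KTheory}(\ref{Stab}), $E$ is the kernel of $\Gamma\to K_1(R)$. Given $x$, take $s\in\up S$ with $sx,sx\inv\in M_n(R)$. If $\gamma=1+s^2Y\in\Gamma(s^2)$, then
$$\gamma=1+(Ysx\inv)(sx),\qquad x\gamma x\inv=1+(sx)(Ysx\inv).$$
These have the same class in $K_1(R)$ by Theorem~\ref{KTheory}(\ref{Swap}).

(2) \emph{$n=2$ and $\OO^\times$ is finite.} Then $\SL_1(\Lambda)$ is infinite, and Lemma~\ref{Euclid} applies with $\ell=1$. For $s=1$ it shows that $\GL_2(R)$ is the product of $E$ and the diagonal group. So $E$ is normal in $\GL_2(R)$, with abelian quotient. For $s\in\up S$, $t=\diag(s,1)$ and $\gamma\in\Gamma(s)$, it shows that $\gamma$ and $t\inv\gamma t$ lie in the same coset $\diag(w,w')E$. So $t$ is admissible. The conjugates of $E$ by the matrices $t^{\pm1}$ generate $\G$, and we are done.

(3) \emph{$n=2$ and $\OO^\times$ is infinite.} Fix $\gamma_0\in\Gamma$ and put $P=E\cap\gamma_0E\gamma_0\inv$. Let $X$ be the set of $x\in\GL_2(\up D)$ for which there is $q\in\up\N$ with
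\begin{equation}\label{Double}
x\gamma x\inv\in P\gamma P\qquad\text{for all }\gamma\in\Gamma(q).
\end{equation}
The set $X$ is closed under products. Indeed, $P\gamma P\subseteq\Gamma$, and $x\gamma x\inv$ is congruent to $1$ to any prescribed modulus when $q$ is sufficiently divisible.

Let $t$ be as in Lemma~\ref{Units} and let $g\in\GL_2(\up D)$. Lemma~\ref{Conjugation}, applied to $g$ and to $\gamma_0\inv g$, gives $q_1$ with $gE(q_1)g\inv\subseteq P$. Choose $q$ so that $g\inv\Gamma(q)g$ lies in $\GL_2(R)$ and is trivial modulo $q_1$. Lemma~\ref{Units} then shows that $gt^{\pm1}g\inv\in X$. Each elementary matrix over $\up D$ is a commutator of $t$ with another one, hence a product of two conjugates of $t^{\pm1}$. Thus $\G\subseteq X$.

Let $x\in E$ and take $q$ as in (\ref{Double}). By Lemma~\ref{Dense} there is $\gamma\in\gamma_0E\cap\Gamma(q)$. Then
$$x\gamma_0E=x\gamma x\inv E\subseteq P\gamma_0E=\gamma_0E.$$
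As $\gamma_0$ is arbitrary, $E$ is normal in $\Gamma$. Now (\ref{Double}) gives, for each $x\in\G$, a $q\in\up\N$ with $\delta(x\gamma x\inv)=\delta(\gamma)$ on $\Gamma(q)$. Taking $x\in\Gamma$ and using Lemma~\ref{Dense} again, we see that $H$ is abelian.

It remains to make $q$ prime to $N$. As in case (2), it is enough to do this for $x=\diag(s_0,s_0\inv)\in\G$ with $s_0\in\up S$. Write $q=q_0s$ as in the proof of Lemma~\ref{Dense}. We may assume that $s_0^2\mid s$. Let $\gamma\in\Gamma(s)$. Its image modulo $q_0$ lies in $E_2(R/q_0R)$, and $s$ is invertible modulo $q_0$. So $\gamma=\eta\gamma_1$ with $\eta\in E(s)$ and $\gamma_1\in\Gamma(q)$. As $x\eta x\inv\in E$, we obtain (\ref{Admissible}).
\end{proof}

The commutative theorem enters the last step through the following lemma.

\begin{lemma}\label{K2}
Let $J$ be the subgroup of $K_2(\up\Ad)$ generated by the image of $K_2(\up\widehat\OO)$ and by the symbols $\{a,\Nrd(x)\}$ with $a\in\up(\OO')^\times$ and $x\in R'^\times$. Then $J$ has finite index.
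\end{lemma}

\begin{proof}
Consider the order $T=\Z+N\OO$ of $K$. We have $T/sT=\widehat\OO/s\widehat\OO$ for $s\in S$, so Theorem~\ref{KTheory}(\ref{MV}) applies to $\up T\to\up\widehat\OO$ and $\up S$. It shows that the cokernel of
$$K_2(\up(T'))\oplus K_2(\up\widehat\OO)\to K_2(\up\Ad)$$
embeds in the kernel of $K_1(\up T)\to K_1(\up(T'))$. This kernel is contained in $SK_1(\up T)=\SL_3(\up T)/E_3(\up T)$, which is finite by Theorem~\ref{CKP}.

The rings $T'$ and $\up(T')$ have exactly one maximal ideal for each prime $p\mid N$, and it has index $p$. By Theorem~\ref{KTheory}(\ref{Symbols}), $K_2(\up(T'))$ is generated by the symbols $\{a,b\}$ with $a,b\in U=\up(T')^\times$. Let $U^+$ be the subgroup of totally positive elements, which has finite index in $U$. By Theorem~\ref{Arithmetic}(\ref{Norms}) and weak approximation, $U^+\subseteq\Nrd(R'^\times)$. Symbols are bimultiplicative and skew-symmetric. Hence the image of $K_2(\up(T'))$ modulo $J$ is a quotient of the finite group $(U/U^+)\otimes(U/U^+)$.
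\end{proof}

\begin{proposition}\label{Finite}
The group $H=\Gamma/E$ is finite.
\end{proposition}

\begin{proof}
We write $H$ additively. Put $\overline\G=\SL_m(\up\Ad)$ and $\overline\Gamma=\SL_m(\up\widehat\OO)$. The congruence subgroups $\overline\Gamma(s)$, $s\in\up S$, form a basis of neighbourhoods of $1$ for a group topology on $\overline\G$. We have $\G\cap\overline\Gamma(s)=\Gamma(s)$. Moreover $\G$ is dense in $\overline\G$, because $\overline\G=E_m(\up\Ad)=E_n(M_d(\up\Ad))$ and $R'$ is dense in $M_d(\up\Ad)$.

\emph{A central extension.} For $g\in\overline\G$ the set $\G\cap g\overline\Gamma$ is a left coset of $\Gamma$. Let $\widetilde\G$ be the set of pairs $(g,f)$, where $g\in\overline\G$ and $f:\G\cap g\overline\Gamma\to H$ satisfies $f(x\gamma)=f(x)+\delta(\gamma)$ for $\gamma\in\Gamma$. Such an $f$ is determined by its value at one point, and this value is arbitrary. Define $(g,f)(g',f')=(gg',f'')$ by requiring that
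\begin{equation}\label{Product}
f''(xy)=f(x)+f'(y)
\end{equation}
for all $x,y\in\G$ sufficiently close to $g$ and $g'$.

To see that $f''$ exists, fix $y_0\in\G\cap g'\overline\Gamma$. Choose $s$ such that $y_0\inv\overline\Gamma(s)y_0\subseteq\overline\Gamma$ and (\ref{Admissible}) holds for $y_0\inv$, and fix $x_0\in\G\cap g\overline\Gamma(s)$. Then $x_0y_0\in gg'\overline\Gamma$. For $x=x_0\gamma$ and $y=y_0\gamma'$, with $\gamma\in\Gamma(s)$ and $\gamma'\in\Gamma$, we have $xy=x_0y_0\cdot y_0\inv\gamma y_0\gamma'$ and
$$f(x)+f'(y)=f(x_0)+f'(y_0)+\delta(y_0\inv\gamma y_0\gamma').$$
So (\ref{Product}) has a unique solution. The product is associative by (\ref{Product}), its identity is $(1,\delta)$, and multiplying on either side by $(1,\delta+h)$ adds the constant $h$ to $f$. Hence $\widetilde\G$ is a group, and it is a central extension of $\overline\G$ by $H$.

The extension has two partial splittings. The first is $\rho:\G\to\widetilde\G$, where $\rho(x)=(x,f)$ with $f(x)=0$. The second is $\tau:\overline\Gamma\to\widetilde\G$, where $\tau(g)=(g,\delta)$. Both are homomorphisms by (\ref{Product}), and
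\begin{equation}\label{Difference}
\rho(\gamma)\inv\tau(\gamma)=\delta(\gamma)\qquad(\gamma\in\Gamma).
\end{equation}

\emph{Comparison with the Steinberg group.} Since $N$ is even, Theorem~\ref{KTheory}(\ref{Steinberg}) applies to $\up\Ad$ and to $\up\widehat\OO$. So $\St_m(\up\Ad)\to\overline\G$ lifts to a homomorphism $\psi:\St_m(\up\Ad)\to\widetilde\G$, which restricts to $\varphi:K_2(\up\Ad)\to H$. On the perfect group $\St_m(\up\widehat\OO)$ the lifts given by $\psi$ and by $\tau$ coincide. In particular $\varphi$ kills the image of $K_2(\up\widehat\OO)$.

Index the rows of an $m\times m$ matrix by the pairs $(i,\alpha)$ with $i\le n$ and $\alpha\le d$. For $i\ne j$ and $r\in M_d(\up\Ad)$ put $X_{ij}(r)=\prod_{\alpha,\beta}x_{(i,\alpha),(j,\beta)}(r_{\alpha\beta})$. The factors commute, so
$$\beta_{ij}(r)=\rho(e_{ij}(r))\,\psi(X_{ij}(r))\inv$$
defines an additive map $\beta_{ij}:R'\to H$. Let $c=N+1$, a unit of $R'$. The element $\prod_\alpha h_{(i,\alpha),(j,\alpha)}(c)$ conjugates $X_{ij}(r)$ to $X_{ij}(c^2r)$, and its image in $\overline\G$ lies in $\G$. Conjugation in $\widetilde\G$ depends only on the image in $\overline\G$, and it fixes $H$. Therefore $\beta_{ij}(c^2r)=\beta_{ij}(r)$. As $R'/(c^2-1)R'$ is finite, the images of the $\beta_{ij}$ generate a finite subgroup $H_0$ of $H$. Consequently, if $x\in\G$ is written as a word in the $e_{ij}(r)$, and $\omega$ is the same word in the $X_{ij}(r)$, then
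\begin{equation}\label{Words}
\rho(x)\equiv\psi(\omega)\bmod H_0 .
\end{equation}

Let $\overline\varphi:K_2(\up\Ad)\to H/H_0$ be induced by $\varphi$. Given $\gamma\in\Gamma$, take $\omega$ as above and a lift $\omega_1\in\St_m(\up\widehat\OO)$ of $\gamma$. Then $\omega\inv\omega_1\in K_2(\up\Ad)$, and by (\ref{Difference}) and (\ref{Words}) its image under $\overline\varphi$ is the class of $\delta(\gamma)$. So $\overline\varphi$ is surjective.

Finally let $a\in\up(\OO')^\times$ and $x\in R'^\times$. The word $h_{12}(ax)h_{12}(a)\inv h_{12}(x)\inv$ is trivial when evaluated in $\G$. By (\ref{Words}), $\overline\varphi$ kills the corresponding word in the $X_{ij}$. In the stable Steinberg group this is the symbol $\{a,x\}$ of two commuting units of $M_d(\up\Ad)$, regarded in $K_2(M_d(\up\Ad))=K_2(\up\Ad)$ \cite[\S\S8--9]{Milnor}. The symbol is multiplicative in $x\in\GL_d(\up\Ad)$. The commutator subgroup of $\GL_d(\up\Ad)$ is $\SL_d(\up\Ad)$, since $\up\Ad$ is a $\Q$-algebra of stable rank one. So we may replace $x$ by $\diag(\Nrd(x),1,\dots,1)$, and the symbol becomes $\{a,\Nrd(x)\}$. Thus $\overline\varphi$ kills the group $J$ of Lemma~\ref{K2}. It follows that $H/H_0$ is finite, and so is $H$.
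\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainSL}]
By Propositions~\ref{Wang} and~\ref{Finite}, $E$ has finite index in $\up(\SL_n(\Lambda))$. Apply Lemma~\ref{Compact}.
\end{proof}

\begin{proposition}\label{Sufficiency}
If no simple component of $A$ is exceptional, then the unit group of every order in $A$ is boundedly generated.
\end{proposition}

\begin{proof}
It suffices to consider $\GL_n(\Lambda)$, where $\Lambda$ is a maximal order in a division algebra $D$ and $M_n(D)$ is not exceptional. Let $\OO$ be the centre of $\Lambda$. The subgroup $\OO^\times\SL_n(\Lambda)$ has finite index, and $\OO^\times$ is a finitely generated abelian group. If $n=1$, then $D$ is a field or a totally definite quaternion algebra, so $\SL_1(\Lambda)$ is finite. If $n\ge2$, then the hypothesis of Theorem~\ref{MainSL} holds.
\end{proof}

\section{Necessity}

The converse follows from two known theorems. The first says that a linear group in characteristic zero which is a product of finitely many cyclic groups generated by semisimple elements is virtually solvable \cite[Theorem~1.1]{CRRZ}. The second says that a non-elementary discrete subgroup of a simple Lie group of real rank one is not boundedly generated \cite{Fujiwara}.

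\begin{proposition}\label{Necessity}
If $A$ has an exceptional component, then no order in $A$ has a boundedly generated unit group.
\end{proposition}

\begin{proof}
The unit group of a maximal order of $A$ maps onto the unit group of a maximal order in each component. So we may assume that $A=M_n(D)$ is exceptional, and consider $\GL_n(\Lambda)$ for a maximal order $\Lambda$ in $D$.

Suppose that $A$ is of type (EC1). Each element of $D$ generates a field, so it is semisimple in the regular representation of $D$ over $\Q$. As $D$ is not a totally definite quaternion algebra, $\SL_1(D_v)$ is non-compact at some infinite place $v$. By strong approximation, $\SL_1(\Lambda)$ maps onto $\SL_d(\OO/\p)$ for almost all primes $\p$ of the centre, where $d\ge2$. Hence $\Lambda^\times$ is not virtually solvable, and the first theorem applies.

Suppose that $A$ is of type (EC2). Then $\SL_2(\Lambda)$ has finite index in $\GL_2(\Lambda)$. Modulo $\pm1$ it is a lattice in the group of orientation preserving isometries of real hyperbolic space of dimension $2$, $3$ or $5$. So the second theorem applies.
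\end{proof}

Propositions~\ref{Sufficiency} and~\ref{Necessity} prove Theorem~\ref{Main}, and hence the equivalence of (1) and (2) in Corollary~\ref{GroupRings}. The rational group algebra of a quotient of $G$ is a direct factor of $\Q G$, so (2) implies (3). Conversely, if $\Q G$ has an exceptional component, then a quotient of $G$ of least order with this property is CSP'-critical. This completes the proof of the corollary.

\end{document}
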